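\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\newcommand{\lasdim}{\ell\text{-}\mathrm{asdim}\,}
\newcommand{\andim}{\dim_{\mathrm{AN}}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\begin{document}

\title[$\ell$-asdim of $\Out(F_n)$]{Linearly-controlled asymptotic dimension of the outer automorphism group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\Out(F_n)$ and $\Aut(F_n)$ have finite linearly-controlled asymptotic dimension, that is, finite Assouad--Nagata dimension, for every $n$. Consequently their asymptotic cones are finite-dimensional, and the groups embed quasisymmetrically into finite products of metric trees.
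\end{abstract}
\maketitle

\section{Introduction}

Our starting point is Smirnov's theorem \cite{Sm} that graph-manifold groups have finite linearly-controlled asymptotic dimension. Hume and Sisto \cite{HS} later found the exact value. Finiteness was extended to all closed $3$-manifold groups by Mackay and Sisto \cite{MS}, and to mapping class groups by Hume \cite{Hu}, building on \cite{BBF}. These later results use quasi-isometric embeddings into products of hyperbolic spaces, a tool that is not available for $\Out(F_n)$. For this group even the finiteness of the ordinary asymptotic dimension is posed as a problem in \cite[\S5.6]{Be}. The closest published result is the theorem of Bestvina, Guirardel and Horbez \cite{BGH} that $\Out(F_n)$ is boundary amenable, which is a weaker property.

\begin{thm}\label{main}
For every $n$, the groups $\Out(F_n)$ and $\Aut(F_n)$, with any word metrics, satisfy
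$$\lasdim\Out(F_n)<\infty,\qquad \lasdim\Aut(F_n)<\infty .$$
\end{thm}

In the corollaries, $\Gamma$ is either of these groups and $d$ is a word metric.

\begin{cor}\label{c1}
The asymptotic dimension of $\Gamma$ is finite, and the topological dimensions of its asymptotic cones are bounded in terms of $n$.
\end{cor}

\begin{cor}\label{c2}
There is $N$ such that $(\Gamma,d^p)$ is bi-Lipschitz equivalent to a subset of a product of $N$ metric trees whenever $p>0$ is small enough.
\end{cor}

\begin{cor}\label{c3}
There is $C$ such that any $\lambda$-Lipschitz map from a subset of $\Gamma$ to a Banach space or an Hadamard space extends to a $C\lambda$-Lipschitz map on $\Gamma$.
\end{cor}

We argue by induction on $n$. The role of the blocks of a graph-manifold is played by the stabilizers of free splittings. The task is to assign to every point a block at distance $O(r)$ so that only boundedly many choices occur in each ball of radius $r$.

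Several tools are borrowed. Our surgery is a combinatorial form of Hatcher's sphere surgery \cite{Ha}, performed on many systems at once as in \cite{HOP}. The use of subgroups to obtain Lipschitz maps of spines is due to Handel and Mosher \cite{HM1}. Lemma~\ref{twocol} uses Stallings folds \cite{St} and is modelled on the blue--red decompositions of \cite{HM2}. The windows of Section~\ref{cover} are related to the turning classes of \cite{BGH}.

\section{Preliminaries}

A family of subsets of a metric space is \emph{$D$-bounded} if its members have diameter at most $D$. It has \emph{$r$-multiplicity at most $N$} if every set of diameter at most $r$ meets at most $N$ members.

\begin{dfn}
We have $\lasdim Y\le N-1$ if there is $C$ such that, for all large $r$, the space $Y$ has a $Cr$-bounded covering of $r$-multiplicity at most $N$. Requiring this for all $r>0$ defines the \emph{Assouad--Nagata dimension} $\andim Y$.
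\end{dfn}

This agrees with the definition by colored coverings \cite[Proposition~2.5]{LS}. Our spaces have integer distances, so the two dimensions coincide, and we just say \emph{dimension}. Finite dimension passes to finite products and to quasi-isometrically embedded spaces. Coverings can always be shrunk to partitions.

The next lemma replaces the standard two-colored covering of a tree.

\begin{lem}\label{forest}
Let $v$ be a map from a metric space $Y$ to the vertices of a rooted forest, and let $D>0$. Call $A\subset Y$ \emph{aligned} if $v(A)$ lies in a subpath $\Pi$ of a path to a root, with $\diam v^{-1}(\Pi)\le D$. If all singletons are aligned, then $Y$ has a $2D$-bounded partition such that each aligned set meets at most two members.
\end{lem}

\begin{proof}
Go through the vertices of $v(Y)$, starting from the roots. Declare $w$ a \emph{head} if there is no head yet between $w$ and the root, or if the nearest such head $h$ satisfies $\diam v^{-1}[w,h]>D$. Label $y$ by the first head $h$ on the path from $v(y)$ to the root. Then $y$ is within $D$ of every point of the nonempty set $v^{-1}(h)$, so the partition by labels is $2D$-bounded. If an aligned set had three labels, then $\Pi$ would contain two consecutive heads, which is impossible.
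\end{proof}

We use some standard facts about free groups. Vertex stabilizers of an action on a tree with trivial edge stabilizers are free factors. Free factors are closed under taking roots. A free factor contained in another one is a free factor of it, so a proper inclusion of free factors of finite rank increases the rank.

\section{The model}

\subsection{Description of the model}
Let $G$ be a free group of finite rank and $\Omega$ a nonempty free $G$-set with finitely many orbits. A \emph{marked tree} is a cocompact simplicial $G$-tree without inversions and with trivial edge stabilizers, together with an equivariant map from $\Omega$ to its vertices. We require that every half-tree contain a marked vertex and that every unmarked vertex have valence at least three. Elements of $\Omega$ also denote the vertices they mark.

We identify an oriented edge with its \emph{cut}, the set of elements of $\Omega$ on its terminal side. A marked tree is determined by its set $x$ of cuts. We call $x$ itself a marked tree, and write $T_x$ for the tree and $|pq|_x$ for its path metric. An inclusion $y\subset x$ corresponds to an equivariant collapse $\kappa\colon T_x\to T_y$. The \emph{orbit} of a cut consists of its translates and their complements.

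The \emph{model} $X(G,\Omega)$ is the graph whose vertices are the marked trees with free action, two of them being adjacent if one contains the other. It is locally finite. It is also connected: every such tree collapses to one with a single vertex orbit, and a Nielsen move, or a move of one marked orbit along an edge, takes at most two steps.

Let $E(G,\Omega)$ be the graph of pairs $(x,p)$, where $x\in X(G,\Omega)$ and $p$ is a vertex of $T_x$. We join $(x,p)$ to $(x,q)$ if $p,q$ are adjacent, and to $(y,\kappa p)$ if $y\subset x$. The metrics of both graphs are denoted by $d$. The \emph{cost} of a segment $[p,q]\subset T_x$ is
$$c_x(p,q)=d\big((x,p),(x,q)\big)\le|pq|_x .$$
It is $G$-invariant.

Collapses preserve medians. Hence a triple in $\Omega$ defines a $1$-Lipschitz map $X(G,\Omega)\to E(G,\Omega)$, which sends $x$ to the median of the triple in $T_x$. We call such a map a \emph{section}. Every vertex of $E(G,\Omega)$ lies on a section. In particular,
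\begin{equation}\label{costlip}
|c_x(\omega,\omega')-c_y(\omega,\omega')|\le 2d(x,y)\qquad(\omega,\omega'\in\Omega).
\end{equation}
Projecting each tree onto the segment between two given sections is a $1$-Lipschitz self-map of $E(G,\Omega)$. Therefore \emph{a subsegment costs no more than the whole segment}.

\subsection{Pull-backs}
Let $H\le G$ be finitely generated, and let $\Theta$ be a nonempty free $H$-set with finitely many orbits. Given $x\in X(G,\Omega)$ and an $H$-equivariant map $\alpha$ from $\Theta$ to the vertices of $T_x$, let $\alpha^*x\in X(H,\Theta)$ be the convex hull of $\alpha(\Theta)$, with unmarked vertices of valence two erased. Its cuts are the nontrivial preimages of half-trees. Pull-back along equivariant maps $\Theta\to\Omega$ is thus functorial.

\begin{lem}\label{pull}
{\rm(a)} Suppose that $\alpha(\theta)$ is defined for all $x$ by a section depending equivariantly on $\theta$. Then $x\mapsto\alpha^*x$ is $1$-Lipschitz. It lifts to a $2$-Lipschitz map $E(G,\Omega)\to E(H,\Theta)$ sending $p\in T_x$ to a nearest vertex of $\alpha^*x$.

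{\rm(b)} If $\Theta$ has $k$ orbits, then for arbitrary maps $\alpha$ to $T_x$ and $\alpha'$ to $T_{x'}$,
$$d(\alpha^*x,\alpha'^*x')\le(4k+1)\max_\theta d\big((x,\alpha\theta),(x',\alpha'\theta)\big).$$
\end{lem}

\begin{proof}
(a) A collapse maps hull onto hull, so pull-back preserves inclusions. Collapses also commute with the nearest point projections to the hulls. Rounding the projection to an endpoint of the edge of $\alpha^*x$ that contains it creates a discrepancy of at most one edge. Adjacent vertices of $T_x$ project into a common closed edge.

(b) Let $D$ be the maximum. Extend $\alpha$ by sections and move $x$ to $x'$. This takes at most $D$ steps, after which $c_{x'}(\alpha\theta,\alpha'\theta)\le2D$. Now move one orbit of $\Theta$ at a time along a path of length at most $2D$ in $E(G,\Omega)$, while the other orbits follow sections. A collapse or its inverse moves the pull-back by at most $1$. A step along an edge of the tree moves it by at most $2$, because marking the midpoint of that edge gives a tree that collapses to both pull-backs.
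\end{proof}

\subsection{The inductive statement}
For $z,x\in X(G,\Omega)$, let $\lambda(z,x)$ be the least $\lambda\ge1$ such that
$$c_x(\omega,\omega')\le\lambda\,(|\omega\omega'|_z+1)\quad\text{for all }\omega,\omega'\in\Omega .$$

\begin{thm}\label{ind}
For every pair $(G,\Omega)$:
\begin{enumerate}
\item[(A)] there is $C$ such that $d(z,x)\le C\lambda(z,x)$ for all $z,x\in X(G,\Omega)$;
\item[(B)] $X(G,\Omega)$ has finite dimension.
\end{enumerate}
\end{thm}

In rank zero the model is finite. From now on $F$ has rank $n\ge1$, and \emph{we assume Theorem~\ref{ind} in all smaller ranks}. The sign $\lesssim$ denotes an inequality up to a factor depending only on $n$ and, in Lemma~\ref{red}, on the number of orbits of $\Omega$.

Put $X=X(F,F)$ and $E=E(F,F)$. The group $\Aut(F)$ acts on $X$ properly and cocompactly. Fix a basis $a_1,\dots,a_n$ with Cayley tree $b\in X$, and put
$$\|x\|=\max_i c_x(1,a_i).$$
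Let $X'\subset X$ consist of the trees in which the vertex $1$ lies on the axis of $a_1$. Let $\sigma$ be the pull-back along $g\mapsto\operatorname{median}(g,ga_1,ga_1^{-1})$. It is a $1$-Lipschitz retraction $X\to X'$, so any two points of $X'$ are joined by a geodesic of $X$ lying in $X'$.

\begin{prop}\label{pA}
$d(b,x)\lesssim\|x\|$ for all $x\in X$.
\end{prop}

\begin{prop}\label{pB}
$X'$ has finite dimension.
\end{prop}

\begin{lem}\label{red}
Proposition~\ref{pA} implies {\rm(A)} in rank $n$, and Proposition~\ref{pB} implies {\rm(B)} in rank $n$.
\end{lem}

\begin{proof}
(A) Collapse a maximal tree in $T_z/F$. The result is $\alpha^*b$ for a suitable basis, where $\alpha(g\omega_j)=g$ for suitable orbit representatives $\omega_1,\dots,\omega_k$. In $T_z$, the points $\omega_j$ and $a_i\omega_1$ are at bounded distance from $\omega_1$. Put $\beta(g)=g\omega_1$ and $\lambda=\lambda(z,x)$. Lemma~\ref{pull}(a) gives $\|\beta^*x\|\lesssim\lambda$. By symmetry Proposition~\ref{pA} holds for every basis, so $d(\alpha^*b,\alpha^*\beta^*x)\lesssim\lambda$. Finally, $d(\alpha^*\beta^*x,x)\lesssim\lambda$ by Lemma~\ref{pull}(b).

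(B) First fix $x\in X$, a root $o\in T_x$ and $s\ge1$, and give the vertices of $T_x$ the metric $c_x$. Let $v(p)$ be the first vertex of $[p,o]$ at cost more than $s$ from $p$, or $o$ if there is none. Then $c_x(p,v(p))\le s+1$. If $c_x(p,p')\le s$, then both $v(p)$ and $v(p')$ lie between $o$ and the median of $p,p',o$, and $[v(p),v(p')]$ costs at most $3s+2$. So sets of diameter at most $s$ are aligned, with $D=5s+4$. By Lemma~\ref{forest} there is an $18s$-bounded partition of $s$-multiplicity at most $2$.

Let $E'\subset E$ be the preimage of $X'$. Take a $Cr$-bounded partition of $X'$ of bounded $r$-multiplicity, a member $U$ and a point $x\in U$. Sections move the preimage of $U$ into the fiber over $x$, by at most $Cr$. Pull back the above partition of this fiber, with $s=(2C+1)r$. Doing so for all $U$ shows that $E'$ has finite dimension.

Now choose orbit representatives $\omega_1,\dots,\omega_k$ in $\Omega$ and define $\beta$ as above. For $x\in X(F,\Omega)$, let $p_j$ be a vertex of the pull-back $\sigma\beta^*x$ nearest to $\omega_j$ in $T_x$. The map
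$$x\mapsto\big((\sigma\beta^*x,p_j)\big)_j\in(E')^k$$
is Lipschitz by Lemma~\ref{pull}(a). The distances $|\omega_jp_j|_x$ are bounded. So, by Lemma~\ref{pull}(b), $x$ is at bounded distance from the pull-back of $\sigma\beta^*x$ along $g\omega_j\mapsto gp_j$. A second application of Lemma~\ref{pull}(b) shows that the map is a quasi-isometric embedding.
\end{proof}

For $n=1$ the graph $X$ is finite. So it remains to prove the two propositions for $n\ge2$.

\subsection{Blocks}
Unless stated otherwise, trees are now marked by $\Omega=F$. For $S\subset F$, let $\delta S$ be the set of oriented edges $(g,h)$ of $T_b$ with $g\notin S$ and $h\in S$. Two sets are \emph{nested} if one of them or its complement is disjoint from the other or its complement. By Dunwoody's structure tree theorem \cite{Du}, marked trees are exactly the finite unions of orbits of nonempty proper subsets $S\subset F$, with $\delta S$ finite, whose members are pairwise nested. An Euler characteristic count shows that a marked tree has fewer than $3n$ orbits of edges and at most $2n$ orbits of vertices.

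A \emph{splitting} is a nonempty marked tree in which no cut contains $a_1$ and $a_1^{-1}$ but not $1$. The points of $X'$ are exactly the splittings with free action. Every vertex stabilizer $F_p$ of a splitting has rank less than $n$. Indeed, if $F$ fixed $p$, then the edge from $p$ towards $1$ would have the cut $\{1\}$.

Let $u$ be a splitting. For a vertex $p$ of $T_u$, let $\Lk p$ consist of the edges starting at $p$ and the elements of $F$ that mark $p$. This is a free $F_p$-set with fewer than $6n$ orbits. The \emph{block} $Q_u$ is the set of equivariant families $q=(q_p)$ with $q_p\in X(F_p,\Lk p)$, endowed with the maximum metric. It is a product of at most $2n$ models of smaller rank, and there are finitely many isometry types of these. Thus \emph{the blocks have finite dimension, with uniform constants}.

Replacing each vertex $p$ of $T_u$ by the tree $q_p$ gives a point $\widehat q\in X$ containing $u$. This operation preserves inclusions in each factor, so
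\begin{equation}\label{hat}
d(\widehat q,\widehat{q'})\le2n\,d(q,q').
\end{equation}
Conversely, let $u\subset x\in X$. For $e\in\Lk p$, let $o_x(e)\in T_x$ be the initial vertex of the edge $e$, or the vertex marked by $e$. Pulling back along these maps defines $\res_ux\in Q_u$, and $\widehat{\res_ux}=x$.

Choose equivariantly an element $\omega(e)$ in the cut of each edge $e\in u$, and put $\omega(g)=g$ for $g\in F$. The pull-back $\omega^*\colon X\to Q_u$ is $1$-Lipschitz. If $x\supset u$, then $\omega^*x$ is obtained from $\res_ux$ by adding the cuts $\{e\}$, for edges $e$, and their complements. Hence $\widehat{\omega^*x}=x$, and
\begin{equation}\label{res}
d(\res_ux,\res_ux')\le d(x,x')+2\qquad(x,x'\supset u).
\end{equation}

\begin{lem}\label{common}
If $z,x\in X'$ have a common cut, then $d(z,x)\lesssim\lambda(z,x)$.
\end{lem}

\begin{proof}
Let $u$ be the orbit of that cut. A shortest reduced path in $T_z$ that starts with a given edge $e$ and ends at a marked vertex contains no two translates of one oriented edge. So we can choose $\omega(e)$ within $6n$ of $o_z(e)$. For $e,e'\in\Lk p$ we then have $|\omega(e)\omega(e')|_z\le|ee'|_{\omega^*z}+12n$. By Lemma~\ref{pull}(a), $\lambda(\omega^*z,\omega^*x)\lesssim\lambda(z,x)$ in each factor of $Q_u$. Apply (A) in smaller rank, and then \eqref{hat}.
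\end{proof}

\section{Surgeries and distances}

\subsection{Tight maps}
An equivariant continuous map $\varphi\colon T_z\to T_x$ is \emph{tight} if it sends vertices to vertices, preserves the marking, and is injective on each segment $[g,ga_i]$. These segments cover $T_z$, and compositions of tight maps are tight. If $x$ is a splitting, then so is $z$.

Suppose that $z,x\in X$, and let $L(\varphi)$ be the largest cost of the image of an edge. Every edge lies in some $[g,ga_i]$, so
\begin{equation}\label{tight}
\lambda(z,x)\le L(\varphi)\le\|x\|.
\end{equation}
Every vertex $p$ of $T_z$ is within $2n$ of a marked vertex, so
\begin{equation}\label{disp}
d\big((z,p),(x,\varphi p)\big)\le d(z,x)+4nL(\varphi).
\end{equation}

\begin{lem}\label{twocol}
Let $x\in X'$ and let $\varphi\colon T_z\to T_x$ be tight. Suppose that $O,O'$ are two orbits of edges of $x$, and that no edge of $z$ has image crossing both. Then $d(z,x)\lesssim\|x\|$.
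\end{lem}

\begin{proof}
Subdivide $T_z$ to make $\varphi$ simplicial. We factor $\varphi$ into equivariant folds, each identifying two edges with a common vertex and the same image. In odd phases, fold edges not lying over $O$ for as long as possible. In even phases, do the same with edges not lying over $O'$. Every fold lowers the number of edge orbits, so we eventually reach $T_x$.

We claim that the number of phases is $\lesssim1$. Let $Y$ be the image, in the current tree, of the forest formed by all original vertices of $T_z$ and the original edges whose images avoid $O$. It contains every edge over $O'$ and no edge over $O$. After an odd phase, each component of $Y$ embeds in $T_x$. If the next phase joins no two components of $Y$, then after it no edges over $O'$ can be folded either, and the process has ended.

Joining components either lowers the number of their orbits, which is at most $2n$, or enlarges the stabilizer of a component. These stabilizers are the vertex groups of the tree obtained by collapsing $Y$. So they are free factors, and their ranks, one for each orbit, sum to at most $n$. This proves the claim.

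Erasing unmarked vertices of valence two at the end of each phase gives $z=z_0,\dots,z_k=x$ in $X'$, with $k\lesssim1$, all mapping tightly to $x$. An odd phase preserves the cuts of the edges over $O$, and an even phase preserves those over $O'$. By Lemma~\ref{common}, \eqref{costlip} and \eqref{tight},
$$d(z_i,z_{i+1})\lesssim\lambda(z_i,z_{i+1})\le\|x\|+2d(z_{i+1},x).$$
Descending induction on $i$ completes the proof.
\end{proof}

\subsection{An elementary surgery}
The \emph{branches} are the vertex sets of the $2n$ components of $T_b\setminus\{1\}$. A set $S\subset F$ is \emph{divided} if $1\notin S$ and $S$ meets at least two branches. Its nonempty intersections with the branches are its \emph{pieces}. The set $\delta S$ is the disjoint union of the sets $\delta P$ over the pieces $P$.

Fix a divided cut $S$. The \emph{children} of $gS$ are the sets $gP$, and those of $gS^c$ are the sets $gP^c$. Every other cut is its own only child. In all cases, $\delta$ of a cut is the disjoint union of $\delta$ of its children.

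\begin{lem}\label{surg}
Let $u$ be a splitting containing $S$, and suppose that no cut of $u$ properly contained in $S$ is divided. Let $u'$ be the set of children of the cuts of $u$. Then $u\cup u'$ and $u'$ are splittings. There is a tight map $T_{u'}\to T_u$ sending each edge $R$ onto the segment formed by the edges having $R$ as a child, and there are at most three of these.
\end{lem}

\begin{proof}
Call a set \emph{harmless} if it is nested with $S$, and neither it nor its complement is a divided proper subset of $S$. A harmless set is nested with every piece. Indeed, its side that misses $1$ contains $S$, or is disjoint from $S$, or lies in one piece. All cuts of $u$ are harmless. In particular, all translates of pieces are nested with $S$.

Let $P=S\cap B$ be a piece, where $B$ is a branch. Clearly $P$ is harmless. We check that $gP$ is harmless for $g\ne1$.

Suppose that $gP\subsetneq S$ is divided. Then $1\in gB$, since otherwise $gB$ lies in one branch. The cut $gS$ meets $S$, and by minimality is not contained in $S$. So it properly contains $S$ or $S^c$. By minimality again, this smaller cut lies in a single set $gB'$. As $gB$ meets both $S$ and $S^c$, we have $B'=B$. Thus $gP$ contains $S$ or $S^c$, a contradiction.

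Suppose that $gP^c\subsetneq S$. Then $gS^c\subsetneq S$, so $gS^c$ lies in a branch $B_0$, and $g\in B_0$. The set $F\setminus gB$ spans a subtree that contains $g$ and misses $1$, so it also lies in $B_0$. Hence $gP^c\subset B_0$ is not divided.

Therefore $u^+=u\cup u'$ is a marked tree. Both $u^+$ and $u'$ are splittings, because $\delta$ of a child is contained in $\delta$ of its parent. The pieces are the maximal cuts of $u^+$ properly contained in $S$. So the terminal vertex $p$ of $S$ in $T_{u^+}$ is unmarked, and its outgoing edges are $S^c$ and the pieces. None of them is a translate of $S$, since $|\delta P|<|\delta S|$. So the initial vertex of $S$ is not in $Fp$.

The tree $T_{u'}$ is obtained from $T_{u^+}$ by collapsing the orbit of $S$. Identify its vertices with those of $T_{u^+}$ outside $Fp$. An edge $R$ then corresponds to the segment consisting of $R$, preceded by $gS$ if $R$ is a child of $gS$, and followed by $hS^c$ if $R$ is a child of $hS^c$. Compose with the collapse onto $T_u$, and straighten the map on each edge. If $g,h$ are adjacent in $T_b$, the image of $[g,h]$ crosses an oriented edge of $T_u$ once for each of its children $R$ with $(g,h)\in\delta R$. So it crosses exactly the edges of $[g,h]\subset T_u$, once each, and the map is tight.
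\end{proof}

\subsection{Simultaneous surgeries}
Let $Z\subset X'$ be finite, and let $\mathcal C_0$ be the union of its members. Given $\mathcal C_t$, choose a divided cut $S\in\mathcal C_t$ minimal under inclusion, and let $\mathcal C_{t+1}$ be the set of all children. There are only finitely many divided cuts in $\mathcal C_t$, because for each of them the hull of $\delta S$ contains $1$. Each step replaces an orbit by finitely many orbits with smaller $|\delta|$, so the process stops at some time $m$. We call it a \emph{schedule} for $Z$. If $R\in\mathcal C_m$ and $(g,h)\in\delta R$, then neither $g^{-1}R$ nor $h^{-1}R^c$ is divided, so $R$ is a cut of $b$.

The terms \emph{descendant} and \emph{ancestor} refer to the schedule. For $y\in Z$, let $y_t$ be the set of descendants at time $t$ of the cuts of $y$. By Lemma~\ref{surg}, $y_t\in X'$ and $y_m=b$, and for $s\le t$ there is a tight map $T_{y_t}\to T_{y_s}$ sending each edge onto the segment of its ancestors.

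Let $I_t(y,R)\subset T_y$ be the segment formed by the ancestors in $y$ of $R\in\mathcal C_t$. Let $\ell_t(y,R)$ be its cost, taken to be $0$ when $R\notin y_t$. Put $L_t(y)=\max_R\ell_t(y,R)$. The number $\ell_t(y,R)$ depends only on the orbit of $R$, and it does not decrease when we pass to a descendant. Also
\begin{equation}\label{step}
d(y_t,y_{t+1})\le2,\qquad L_0(y)=1,\qquad L_t(y)\le L_{t+1}(y)\le3L_t(y).
\end{equation}

\begin{lem}\label{flow}
{\rm(a)} If $y,y'$ are joined in $Z$ by a path of length $k$, then
$$d(y_t,y'_t)\le k,\qquad |\ell_t(y,R)-\ell_t(y',R)|\le2k.$$

{\rm(b)} Suppose that a path of length $k$ in $E$ from $(x,1)$ to $(x,a_i)$ consists of points $(y,p)$ with $y\in Z$ and $p\in[1,a_i]$. Then $c_{x_t}(1,a_i)\le2k$.
\end{lem}

\begin{proof}
(a) It suffices to take $y\subset y'$. Then $y_t\subset y'_t$. The segment $I_t(y',R)$, if nonempty, collapses onto $I_t(y,R)$, or to a point if $R\notin y_t$.

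(b) An edge $S$ of $[1,a_i]\subset T_y$ has a unique descendant $S^t$ with $(1,a_i)\in\delta S^t$, and it does not depend on $y$. The map $S\mapsto S^t$ is a monotone surjection onto the edges of $[1,a_i]\subset T_{y_t}$. It sends the edges of $[1,p]$ onto those of a segment $[1,p^t]$. Moving $p$ by an edge moves $p^t$ by at most an edge. If $y\subset y'$ and $p\in[1,a_i]\subset T_{y'}$, then by monotonicity $\kappa(p^t)$ and $(\kappa p)^t$ can be separated only by the last edge of $[1,p^t]$. So the map $(y,p)\mapsto(y_t,p^t)$ at most doubles the length of the path.
\end{proof}

\subsection{Proof of Proposition~\ref{pA}}
Put $f(L)=\sup\{d(b,x):\|x\|\le L\}$ for $L\ge1$. This does not depend on the basis. It is finite, because $\Aut(F)$ acts cocompactly on $X$ and, for given $x$, only finitely many $g$ satisfy $c_x(1,g)\le L$. Any $z\in X$ collapses to the Cayley tree of a basis whose elements are at distance less than $4n$ from $1$ in $T_z$. Hence
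\begin{equation}\label{f}
d(z,x)\le1+f(4n\lambda(z,x)).
\end{equation}
Put $\rho=L/(24n)$. We show that $f(L)\le f(L/2)+O(L)$ whenever $\rho\ge16$. This gives $f(L)\lesssim L$, as required.

Consider a tree of norm at most $L$, and let $x\in X'$ be its image under $\sigma$. By Lemma~\ref{pull}(b) the tree has moved by $O(L)$, so $\|x\|\lesssim L$. For each $i$ take a geodesic in $E$ from $(x,1)$ to $(x,a_i)$, apply the lift of $\sigma$, and project to the segments $[1,a_i]$. We obtain paths $\gamma_i$ of length $O(L)$ lying over $X'$. Let $Z$ be the set of trees visited by these paths. It is the vertex set of a closed path of length $O(L)$. Fix a schedule for $Z$. By Lemma~\ref{flow} and \eqref{costlip},
\begin{equation}\label{all}
d(x_t,y_t)\lesssim L,\qquad\|y_t\|\lesssim L\qquad\text{for all }y\in Z\text{ and all }t.
\end{equation}
We follow $x_t$ in three stages, stopping early if the time $m$ is reached.

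\emph{Stage 1: every tree acquires an expensive edge.}
Let $\tau(y)$ be the first time with $L_t(y)\ge\rho$, or $m$ if there is none. By \eqref{step} and \eqref{tight}, $\lambda(y_{\tau(y)},y)\le3\rho$. Let $\tau_1=\max_{y\in Z}\tau(y)$. Applying \eqref{f} to a tree attaining the maximum, and then \eqref{all}, we get
$$d(x,x_{\tau_1})\le f(L/2)+O(L).$$
If $\tau_1<m$, then $L_t(y)\ge\rho$ for all $y\in Z$ and $t\ge\tau_1$.

\emph{Stage 2: one edge becomes expensive for all trees.}
Choose $y^1,\dots,y^M$ along the closed path, with $M\lesssim1$, such that consecutive ones are within $\rho/4$ along the path and every vertex of the path is within $\rho/4$ of one of them. We construct times $\tau_j$ and cuts $R_j$ such that
$$\ell_{\tau_j}(y^k,R_j)\ge\rho\quad\text{for all }k\le j.$$
Stage~1 provides $R_1$. Given $R_j$, put $y=y^{j+1}$. By Lemma~\ref{flow}(a), $R_j\in y_{\tau_j}$. Choose $R'$ with $\ell_{\tau_j}(y,R')\ge\rho$. Let $\tau_{j+1}\ge\tau_j$ be the first time at which the orbits of $R_j$ and $R'$ have a common descendant $R_{j+1}$, or $m$ if there is no such time. Such a descendant has the required property. At all earlier times $t\ge\tau_j$, Lemma~\ref{twocol} applies to $T_{y_t}\to T_{y_{\tau_j}}$. Together with \eqref{step} and \eqref{all}, it gives $d(x_{\tau_j},x_{\tau_{j+1}})\lesssim L$.

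So, after a further distance $O(L)$, we have a time $\tau$ and a cut $R$ with $\ell_\tau(y,R)\ge\rho/2$ for every $y\in Z$.

\emph{Stage 3: this edge is split only boundedly many times.}
We claim that $|\delta R|\lesssim1$. The number $|\delta R|$ counts the pairs $(i,R')$ with $R'$ in the orbit of $R$ and $(1,a_i)\in\delta R'$. Fix such a pair. For a point $(y,p)$ of $\gamma_i$, consider the cost of $[1,p]\cap I_\tau(y,R')$, taken to be $0$ if this set is empty. It starts at $0$, ends at a value at least $\rho/2$, and changes by at most $2$ at each step. So it lies strictly between $0$ and $\rho/2$ at no fewer than $\rho/8$ positions of $\gamma_i$. At these positions $p$ is interior to $I_\tau(y,R')$. For fixed $i$ and $y$, tightness shows that these interiors are disjoint for distinct $R'$. Since $\gamma_i$ has length $O(\rho)$, the claim follows.

Now follow $R$ to time $m$, choosing a child at each step. The cut changes at most $|\delta R|$ times. If it is unchanged from time $s$ to time $t$, then Lemma~\ref{common}, \eqref{tight} and \eqref{all} give $d(x_s,x_t)\lesssim\|x_s\|\lesssim L$. Hence $d(x_\tau,b)\lesssim L$. Adding up the three stages completes the proof. \qed

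\medskip
By Lemma~\ref{red}, statement (A) is now available in rank $n$.

\section{Coverings of the model}\label{cover}

Here is the plan. By (A), surgery on a tree $y$ either reaches $b$ or produces an edge of cost at least $3r$ within distance $O(r)$. By Lemma~\ref{flow}, the same edge appears for all trees within $r$ of $y$. So a set of diameter $r$ determines only boundedly many sequences of blocks. Such a sequence may be very long, and we still have to choose a position in it. We show that the natural maps along the sequence lose information only boundedly many times. Between two such times a point is determined, up to $O(r)$, by a point of one block and a position in a tree.

\subsection{Transport between blocks}
Fix a finite set $Z\subset X'$ and a schedule for it. A \emph{node} is a pair $(u,t)$, where $u$ is a splitting contained in $y_t$ for some $y\in Z$. We usually omit $t$. For $t<m$, its \emph{successor} is the set of children of the cuts of $u$, at time $t+1$. The nodes form a forest with roots at time $m$. We write $v\preceq u$ if $u$ lies on the path from $v$ to a root.

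For $v\preceq u$, composing the maps of Lemma~\ref{surg} gives a tight map $\varphi\colon T_u\to T_v$. Its derivative $D\varphi\colon\Lk p\to\Lk\varphi(p)$ sends an edge to the first edge of its image and fixes the elements of $F$. Define
$$\pi_{vu}\colon Q_v\to Q_u,\qquad(\pi_{vu}q)_p=(D\varphi|_{\Lk p})^*q_{\varphi(p)}.$$
These maps are $1$-Lipschitz, and $\pi_{uw}\pi_{vu}=\pi_{vw}$.

The sets $D\varphi(\Lk p)$, for vertices $p$ of $T_u$, are the \emph{$v$-windows} of $u$. Every $v$-window of the successor of $u$ is contained in a $v$-window of $u$. We call $u$ a \emph{$v$-jump} if it is a root, or if some $v$-window of $u$ is contained in no $v$-window of its successor.

\begin{lem}\label{jump}
{\rm(a)} If $v\preceq v'\preceq u$ and $u$ is a $v$-jump, then $u$ is a $v'$-jump.

{\rm(b)} For every $v$, the number of $v$-jumps is $\lesssim1$.

{\rm(c)} If $v\preceq u\preceq w$ and there is no $v$-jump in $[u,w)$, then
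$$d(\pi_{vu}q,\pi_{vu}q')\le d(\pi_{vw}q,\pi_{vw}q')\qquad(q,q'\in Q_v).$$
\end{lem}

\begin{proof}
(a) The $v$-windows are the images of the $v'$-windows under the derivative of $T_{v'}\to T_v$.

(b) Let $W\subset W'$ be $v$-windows defined by vertices $p,p'$, possibly of different trees. They are subsets of a free $F$-set, and are finite unions of orbits of $F_p$ and $F_{p'}$ respectively. So $F_p\cap F_{p'}$ has finite index in $F_p$. Since $F_{p'}$ is closed under roots, $F_p\le F_{p'}$. Therefore
$$h(W)=6n\rank F_p+|W/F_p|\le6n^2$$
depends only on $W$ and is strictly monotone under inclusion.

Assign to $u$ the sum of $(2n+1)^{h(W)}$ over the orbits of its maximal $v$-windows. There are at most $2n$ such orbits, so this positive integer is $\lesssim1$. If $u$ is not a jump, its successor has the same maximal windows. If $u$ is a jump other than the root, some maximal windows are lost, and every new maximal window is properly contained in a lost one. Since there are at most $2n$ new orbits, the sum strictly decreases.

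(c) Let $\varphi\colon T_u\to T_v$ and $\psi\colon T_w\to T_v$ be the tight maps. For each vertex $p$ of $T_u$ there is a vertex $p'$ of $T_w$ with $D\varphi(\Lk p)\subset D\psi(\Lk p')$. As above, $F_p\le F_{p'}$. Since $F_p$ acts freely on $\Lk p$, there is an $F_p$-equivariant map $\beta\colon\Lk p\to\Lk p'$ with $D\psi\circ\beta=D\varphi$. Then $(\pi_{vu}q)_p=\beta^*(\pi_{vw}q)_{p'}$ for all $q$, and $\beta^*$ is $1$-Lipschitz.
\end{proof}

\subsection{Constructing a covering}
We now prove Proposition~\ref{pB}. Let $r\ge1$. It suffices to find, for every finite $Z_0\subset X'$, an $O(r)$-bounded partition of $r$-multiplicity $O(1)$. Indeed, we can then exhaust $X'$ by finite sets and pass to a pointwise limit of the equivalence relations along a subsequence. Let $Z$ be the $r$-neighborhood of $Z_0$ in $X'$, and fix a schedule for $Z$.

By (A) and \eqref{tight}, the points $y\in Z_0$ with $L_m(y)<15r$ lie within $O(r)$ of $b$. We put them into one member of the partition and remove them from $Z_0$.

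For the remaining points and $1\le k\le5$, let $t_k(y)$ be the first time with $L_t(y)\ge3kr$. By \eqref{step}, \eqref{tight} and (A),
\begin{equation}\label{near}
L_t(y)\le45r\quad\text{and}\quad d(y,y_t)\lesssim r\qquad\text{for }t\le t_5(y).
\end{equation}
By Lemma~\ref{flow}(a),
\begin{equation}\label{inter}
t_k(y)\le t_{k+1}(y')\qquad\text{if }d(y,y')\le r.
\end{equation}

Choose a cut $R(y)$ with $\ell_{t_1(y)}(y,R(y))\ge3r$. Its orbit is a node at time $t_1(y)$. On the path from this node to the root, let $v(y)$ and $u(y)$ be the nodes at times $t_3(y)$ and $t_5(y)$. Let $w(y)$ be the first $v(y)$-jump with $u(y)\preceq w(y)$. For $v(y)\preceq u$ put
$$y[u]=\pi_{v(y)u}\big(\res_{v(y)}y_{t_3(y)}\big)\in Q_u .$$

\begin{lem}\label{close}
If $v(y)\preceq u\preceq u(y)$ and $t$ is the time of $u$, then
$$d(y[u],\res_uy_t)\lesssim r\qquad\text{and}\qquad d(\widehat{y[u]},y)\lesssim r.$$
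\end{lem}

\begin{proof}
Put $s=t_3(y)$ and let $\varphi\colon T_u\to T_{v(y)}$ be the tight map. At a vertex $p$ of $T_u$, we are comparing the pull-back of $y_s$ along $e\mapsto o_{y_s}(D\varphi e)$ with the pull-back of $y_t$ along $e\mapsto o_{y_t}(e)$. Map these two vertices to $T_y$. By \eqref{disp} and \eqref{near}, each of them moves by $O(r)$ in $E$. If $e\in F$, the images coincide. If $e$ is an edge, then $D\varphi e$ is an ancestor of $e$, so both images lie in $I_t(y,e)$, which costs at most $45r$. Lemma~\ref{pull}(b) now gives the first estimate. The second follows from it by \eqref{hat} and \eqref{near}.
\end{proof}

Let $A\subset Z_0$ have diameter at most $r$, and fix $x\in A$. For $y\in A$, Lemma~\ref{flow}(a) gives $R(y)\in x_{t_1(y)}$, and $t_1(y)\le t_2(x)$. So the descendants of the orbit of $R(y)$ at time $t_2(x)$ form a splitting contained in $x_{t_2(x)}$. Divide $A$ into at most $2^{3n}$ \emph{parts} according to this splitting. For a part $A'$, let $\mu$ be the node at time $t_4(x)$ on the path from this splitting to the root. By \eqref{inter},
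\begin{equation}\label{mu}
v(y)\preceq\mu\preceq u(y)\qquad(y\in A'),
\end{equation}
and all these nodes lie on that one path.

By Lemma~\ref{jump}(a), each $w(y)$ with $y\in A'$ is a $\mu$-jump. So by Lemma~\ref{jump}(b), $w(y)$ takes $O(1)$ values on $A'$. Moreover, Lemmas~\ref{close} and \ref{flow}(a), together with \eqref{res}, give a constant $C_1=C_1(n)$ such that
\begin{equation}\label{after}
d(y[u],y'[u])\le d(y[\mu],y'[\mu])\le C_1r\qquad(y,y'\in A',\ \mu\preceq u).
\end{equation}

For every node $w$, choose an $O(r)$-bounded partition of the block $Q_w$ of $C_1r$-multiplicity $O(1)$. For a member $U$ of it, define the \emph{class}
$$K(w,U)=\{y\in Z_0: w(y)=w,\ y[w]\in U\}.$$
The classes partition $Z_0$, and we have shown that every part $A'$ meets $O(1)$ classes. It remains to subdivide the classes.

\begin{lem}\label{align}
There is $D\lesssim r$ such that, for every class $K$ and every part $A'$ meeting it, the set $A'\cap K$ is aligned for the map $y\mapsto v(y)$ on $K$.
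\end{lem}

\begin{proof}
Let $K=K(w,U)$. Choose $y^1,y^2\in A'\cap K$ with the earliest and the latest value of $v$. Let $y\in K$ be any point with $v(y^1)\preceq v(y)\preceq v(y^2)$. It suffices to show that $d(y,A')\lesssim r$.

Let $u$ be the earlier of $u(y)$ and $u(y^2)$, so that $v(y)\preceq u\preceq u(y)$. There is no $v(y)$-jump in $[u,w)$. This holds by the definition of $w(y)$ if $u=u(y)$, and by Lemma~\ref{jump}(a) if $u=u(y^2)$. Apply Lemma~\ref{jump}(c) to the points $y[v(y)]$ and $y^1[v(y)]$ of $Q_{v(y)}$. We get
$$d(y[u],y^1[u])\le d(y[w],y^1[w])\le\diam U\lesssim r.$$
By Lemma~\ref{close} and \eqref{hat}, $y$ is within $O(r)$ of $\widehat{y^1[u]}$.

If $u\preceq\mu$, this point is within $O(r)$ of $y^1$, by \eqref{mu} and Lemma~\ref{close}. Otherwise $\mu\preceq u\preceq u(y^2)$. Then it is within $O(r)$ of $\widehat{y^2[u]}$ by \eqref{after}, and hence of $y^2$ by Lemma~\ref{close}.
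\end{proof}

Lemma~\ref{align} applies in particular when $A$ is a singleton. So Lemma~\ref{forest} partitions every class into sets of diameter $O(r)$. A set of diameter at most $r$ has $O(1)$ parts, each part meets $O(1)$ classes, and within a class it meets at most two members. This proves Proposition~\ref{pB}. \qed

\section{Proof of Theorem~\ref{main}}

Propositions~\ref{pA} and \ref{pB} and Lemma~\ref{red} complete the induction, so Theorem~\ref{ind} holds in every rank. The group $\Aut(F_n)$ is quasi-isometric to $X$, and therefore has finite dimension.

The group $\Out(F_1)$ is finite. For $n\ge2$, $\Out(F_n)$ acts properly and cocompactly on the connected graph $\mathcal K_n$, the $1$-skeleton of the spine of Outer space \cite{CV}. Its vertices are the free minimal simplicial $F_n$-trees without vertices of valence two, and its edges are collapses. Passing to the minimal subtree and forgetting the marking is a $1$-Lipschitz map $X\to\mathcal K_n$.

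Following Mosher \cite{Mo}, fix three distinct ends of $F_n$, and in each tree let $1$ mark their median. This commutes with collapses, so it defines a $1$-Lipschitz right inverse $\mathcal K_n\to X$. Thus $\mathcal K_n$ embeds isometrically in $X$, and $\Out(F_n)$ has finite dimension. \qed

\section{Applications}

Let $\Gamma$ be $\Out(F_n)$ or $\Aut(F_n)$, and put $N=\andim\Gamma+1$. The asymptotic dimension of $\Gamma$ is at most $N-1$ by definition. Dydak and Higes \cite{DH} proved that the topological dimension of any asymptotic cone of a metric space is at most its linearly-controlled asymptotic dimension. This gives Corollary~\ref{c1}.

For a metric space $(Y,d)$ with $\andim Y\le N-1$, Lang and Schlichenmaier \cite[\S1]{LS} proved the following two statements. For all small $p>0$, the space $(Y,d^p)$ has a bi-Lipschitz embedding into a product of $N$ metric trees. Lipschitz maps from subsets of $Y$ to a complete space that is Lipschitz connected in all dimensions extend to $Y$, with loss of a factor depending only on $Y$ and the connectivity constants. Banach spaces and Hadamard spaces satisfy this hypothesis with uniform constants. Corollaries~\ref{c2} and \ref{c3} follow.

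Our argument does not determine the dimension: multiplicities are multiplied at each step of the induction, and the resulting bound is very large. For $n\ge2$, free abelian subgroups of maximal rank give $\andim\Out(F_n)\ge2n-3$, and $2n-3$ is the virtual cohomological dimension \cite{CV}. For graph-manifold groups the corresponding lower bound is the exact value \cite{HS}, and we expect the same here.

\begin{hyp}
$\andim\Out(F_n)=2n-3$ for all $n\ge2$.
\end{hyp}

\end{document}
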